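\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\G}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Global Weak Solutions of the Willmore Flow]{Global Weak Solutions of the Willmore Flow for Closed Surfaces of Arbitrary Energy}
\author{Claude}
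\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global weak solutions of the Willmore flow from any closed oriented surface in $\R^n$ with square integrable second fundamental form. Energy, genus and codimension are arbitrary, and branch points are allowed. In particular, a smooth Willmore flow can always be continued past a singular time. The solutions satisfy the equation and the optimal dissipation inequality with no defect terms, and they agree with the classical flow as long as it is smooth and embedded. The construction uses minimizing movements for a dissipation potential defined by convex duality. The energy convergence needed to pass to the limit is proved, using an integrability estimate that holds uniformly near branch points.
\end{abstract}

\maketitle

\section{Introduction}

The shape of a lipid membrane is governed mainly by its resistance to bending \cite{Helfrich}. The simplest measure of bending for an immersed surface $f:\Sigma\to\R^n$ with mean curvature vector $H$ is the Willmore energy $W(f)=\frac12\int|H|^2\,d\mu$. This energy does not see length scales. A relaxing surface can therefore pinch a neck or shrink a loop at bounded cost, and a description of the relaxation for all times has to accommodate such events.

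The steepest descent of $W$ in $L^2$ is the Willmore flow
\begin{equation}\label{flow}
(\partial_tf)^\perp=-w,\qquad w=\Delta^\perp H+\sum_{k,l}\big(A(e_k,e_l)\cdot H\big)A(e_k,e_l)-\frac12|H|^2H .
\end{equation}
Here $A$ is the second fundamental form, $e_1,e_2$ is an orthonormal tangent frame, and $\Delta^\perp$ is the Laplacian of the normal bundle. By the Gauss--Bonnet theorem, \eqref{flow} is also the gradient flow of $E(f)=\frac12\int|A|^2\,d\mu$. We address the problem of finding global weak solutions of \eqref{flow} for arbitrary initial surfaces, in a class where smooth embedded solutions are unique.

Global smooth solutions are known under restrictions on the data. Simonett \cite{Simonett} treated surfaces near a round sphere. Kuwert and Sch\"atzle bounded the lifespan from below in terms of the concentration of curvature \cite{KS2}. They proved convergence for small tracefree curvature \cite{KS1} and for spheres in $\R^3$ with $\frac14\int|H|^2\,d\mu\le8\pi$ \cite{KS3}. The same threshold applies to tori of revolution \cite{DMSS}. Above it, Blatt \cite{Blatt} found flows that become singular in finite or infinite time, and the computations in \cite{MS} point to singularities in finite time.

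Much less is known about weak solutions. Palmurella and Rivi\`ere constructed them for spheres with small tracefree curvature \cite{PR1}. For general closed surfaces they obtained an existence time that depends only on quantities defined for weak immersions \cite{PR2}. Neither result reaches past a large concentration of curvature, which may leave behind a surface with branch points and a different topology. The global varifold evolutions of Rupp, Scharrer and Schlierf \cite{RSS} use a Wasserstein distance and describe different dynamics. For the M\"obius-invariant version of the flow, finite-time varifold limits are studied in \cite{AJ}. We know of no earlier global existence result for \eqref{flow} with general data.

De Giorgi's approach to gradient flows encodes the dynamics in a sharp dissipation inequality \cite{AGS}. For mean curvature flow it yields both existence and weak--strong uniqueness \cite{HL}. Our starting point is the form given to it by Laux and Stinson \cite{LS} for the Cahn--Hilliard reaction model. They prescribe a state-dependent convex functional $\cA$ on \emph{potentials}, and they measure velocities only through its Legendre--Fenchel conjugate $\cA^*$. They run minimizing movements with $\cA^*$ frozen at the previous state, and variational interpolation gives the optimal inequality for $\cA+\cA^*$. No distance between states is needed. This suits \eqref{flow}, because the geodesic $L^2$ distance between surfaces vanishes \cite{MM}.

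For us the state is the varifold of the surface, and a potential is a function $\Phi(x,P)$ of position and tangent plane. Up to a regularization, $\cA(\Phi)$ is half the squared $L^2$ norm of the anisotropic mean curvature associated with $\Phi$. The resulting penalty is continuous under varifold convergence, so each time step can be solved among branched surfaces. (A regularized distance is also used by Laux and Poiatti for mean curvature flow; see the account in \cite{ADMS}.)

The difficulty is that $\cA$ and the first variation of $W$ are both quadratic in the curvature, so the passage to the limit requires convergence of the energies. In the sharp interface limit of \cite{LS}, as in \cite{LuSt}, the analogous convergence is a hypothesis. We prove an alternative instead: along a sequence with $w$ bounded in $L^2$, either the energy converges, or a fixed quantum of energy is lost, or the total branching order drops. The last two events can be used only finitely often, and we restart the construction at each of them, as Struwe did for harmonic maps \cite{Struwe}.

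Theorems \ref{thm:unique} and \ref{thm:exist} combine to give the following.

\begin{thm*}
Let $f_0$ be a $W^{2,2}$ branched conformal immersion of a closed Riemann surface into $\R^n$. Then the Willmore flow has a weak solution on $[0,\infty)$ starting from $f_0$ (Definition \ref{def:weak}). At almost every time the solution is of class $W^{4,2}$ away from finitely many branch points, and its velocity $-w$ is given pointwise by \eqref{flow}. If $f_0$ is a smooth embedding, every weak solution coincides with the classical one as long as the latter is smooth and embedded.
\end{thm*}

Section \ref{sec:ass} fixes the class of surfaces and states the results about it that we quote. Section \ref{sec:frame} introduces the dissipation potentials and proves the integrability estimate. Section \ref{sec:discrete} solves the time-discrete problem. In Section \ref{sec:conv} we define strong and weak solutions, prove consistency and weak--strong uniqueness, and then establish compactness and existence.

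The main contribution is unconditional global existence for \eqref{flow} itself, with no Young measures or defect measures in the formulation. We do not claim uniqueness after a singularity or a self-contact, nor smoothness of the weak solution in space-time.

\section{Assumptions}\label{sec:ass}

Let $n\ge3$. We write $\D_r$ for the disc of radius $r$ in $\mathbb C$, $\D=\D_1$, and $\G$ for the manifold of orthogonal projections of $\R^n$ of rank two.

\begin{definition}
A \emph{surface} is a map $f:\Sigma\to\R^n$ on a closed Riemann surface, possibly disconnected or empty, with the following properties. Outside a finite set, $f\in W^{2,2}_{loc}$ and $\partial_kf\cdot\partial_lf=e^{2\lambda}\delta_{kl}$ in holomorphic coordinates, with $\lambda\in L^\infty_{loc}$. Moreover, the area $\mu(\Sigma)$ and the energy $E(f)$ are finite. The \emph{genus} of $f$ is the sum of the genera of the components of $\Sigma$.
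\end{definition}

Let $P:\Sigma\to\G$ be the tangent projection and $\nabla^f$ the tangential gradient. We regard $A$ as a tensor on $\R^n$ whose components $A_{ij}^k$ are tangential in $i,j$ and normal in $k$. Then
\begin{equation}\label{gradP}
\nabla_i^fP_{jk}=A_{ij}^k+A_{ik}^j .
\end{equation}
The total curvature is $K(f)=\frac12\int(|H|^2-|A|^2)\,d\mu=W(f)-E(f)$. The varifold $V(f)$ is the measure on $\R^n\times\G$ given by $\la V(f),\Phi\ra=\int\Phi(f,P)\,d\mu$. Its mass $|V(f)|$ is the area. Convergence of varifolds is tested with compactly supported continuous functions.

We use four known facts.

\begin{enumerate}[label=(\roman*),leftmargin=*]
\item\label{F1} \emph{Branch points} \cite[Theorem 3.1]{KL}. A surface belongs to $W^{2,2}\cap W^{1,\infty}(\Sigma)$. Near each exceptional point, $\lambda-(m-1)\log|z|$ is bounded for an integer $m\ge1$. The points with $m\ge2$ are the branch points, and $b(f)=\sum(m-1)$ is the total branching order. The Gauss--Bonnet formula reads
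\begin{equation}\label{GB}
K(f)=2\pi\big(\chi(\Sigma)+b(f)\big).
\end{equation}

\item\label{F2} \emph{Consequences of the monotonicity formula} \cite{Simon}, \cite[Appendix]{KS3}. A nonempty connected surface satisfies $W(f)\ge8\pi$, hence $E(f)\ge4\pi$. It also satisfies $(\operatorname{diam}f(\Sigma))^2\le C\mu(\Sigma)W(f)$.

\item\label{F3} \emph{Conformal coordinates} \cite[Chapter 5]{Helein}, \cite{Riv2}. A Lipschitz map of a disc with uniformly positive induced metric and Gauss map in $W^{1,2}$ is locally, after a bi-Lipschitz change of coordinates, a $W^{2,2}$ conformal immersion with bounded $\lambda$.

\item\label{F4} \emph{Bubble tree compactness} \cite[Theorem 1 and its proof]{CL}. Let $f_j:\Sigma_j\to\R^n$ be surfaces of genus at most $\gamma$, with bounded areas and energies, and with images in a fixed ball. Along a subsequence there are a surface $f:\Sigma\to\R^n$ of genus at most $\gamma$, a finite set $S\subset\Sigma$ containing its branch points, open sets $U_j\uparrow\Sigma\setminus S$, and smooth embeddings $\psi_j:U_j\to\Sigma_j$ such that:
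\begin{itemize}
\item the complex structures pulled back by $\psi_j$ converge in $C^\infty_{loc}(\Sigma\setminus S)$ to that of $\Sigma$;
\item $f_j\circ\psi_j\rightharpoonup f$ in $W^{2,2}_{loc}(\Sigma\setminus S)$, and on each compact subset of $\Sigma\setminus S$ the induced metrics are uniformly comparable to that of $f$ for large $j$;
\item $\mu_j(\Sigma_j)\to\mu(\Sigma)$.
\end{itemize}
Here $\Sigma$ is obtained from the stratified limit in \cite{CL} by separating the nodes and deleting the components on which the limit map is constant.
\end{enumerate}

We call $\varphi\in C^\infty(\Sigma;\R^n)$ \emph{admissible} if it is constant near each branch point. A \emph{variation} of $f$ is a family $f_s=f+s\varphi$ with $\varphi$ admissible, or a family $f_s=X_s\circ f$ with $X_s$ a smooth family of diffeomorphisms of $\R^n$ and $X_0=\mathrm{id}$. For small $s$, fact \ref{F3} makes $f_s$ a surface for a new complex structure on $\Sigma$. (Punctures remain punctures, since the induced metrics are comparable.) As $K(f_s)$ is continuous in $s$, \eqref{GB} gives
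\begin{equation}\label{invariance}
K(f_s)=K(f),\qquad b(f_s)=b(f).
\end{equation}

\begin{remark}\label{rem:local}
Outside a set of arbitrarily small measure, a $W^{k,2}_{loc}$ map agrees to order $k$ with a $C^k$ map \cite[Chapter 3]{Ziemer}. Two $C^k$ surfaces have contact of order $k$ at almost every point of their intersection, with respect to two-dimensional Hausdorff measure. Taking $k=2$, we see that $P$ and $A$ are almost everywhere functions of the image point, and that they are determined by $V(f)$. We may thus write $E(V)$, $W(V)$ and $K(V)$.
\end{remark}

\begin{lem}\label{lem:closed}
Let $f_j$ be surfaces of genus at most $\gamma$ with bounded areas and energies, and let $V(f_j)\to V$. Then $V$ is induced by a surface of genus at most $\gamma$. The functionals $E$, $E+K$ and $E-K$ are lower semicontinuous along the sequence.
\end{lem}

\begin{proof}
By \ref{F2}, the number of components and their diameters are bounded. Along a subsequence, each component either stays in a fixed ball or leaves every compact set. Discard the latter components and apply \ref{F4}. Along a further subsequence, the gradients of $f_j\circ\psi_j$ converge almost everywhere and locally boundedly. Together with the convergence of the areas, this gives $V=V(f)$. The second fundamental forms converge weakly in $L^2_{loc}(\Sigma\setminus S)$. The three integrands are the nonnegative quadratic forms $\frac12|A|^2$, $\frac12|H|^2$ and $|A|^2-\frac12|H|^2$, so the integrals are lower semicontinuous.
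\end{proof}

\section{Functional Framework}\label{sec:frame}

Consider a variation with $\varphi=\partial_sf_s|_{s=0}$. By \eqref{invariance}, $E(f_s)$ and $W(f_s)$ have the same derivative at $s=0$. Differentiating $H=\Delta_gf$ and $d\mu$, we find that it equals
\begin{equation}\label{firstvar}
\delta W(f)(\varphi)=\int H\cdot\Delta_g\varphi+\sum_{k,l}\Big(\frac12|H|^2\delta_{kl}-2H\cdot A(e_k,e_l)\Big)e_k\cdot\nabla_{e_l}\varphi\;d\mu .
\end{equation}
In a holomorphic chart, with summation over repeated indices, the integrand is $(H\cdot\Delta\varphi+F_l\cdot\partial_l\varphi)\,dx$, where
\begin{equation}\label{stress}
F_l=\Big(\frac12|H|^2\delta_{kl}-2e^{-2\lambda}H\cdot\partial_{kl}f\Big)\partial_kf,\qquad |F|\le Ce^\lambda|A|^2 .
\end{equation}

\begin{definition}
A surface $f$ has \emph{Willmore operator} $w\in L^2(\mu;\R^n)$ if
\begin{equation}\label{wdef}
\delta W(f)(\varphi)=\int w\cdot\varphi\,d\mu
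\end{equation}
for all admissible $\varphi$. We write $\|w\|$ for the norm in $L^2(\mu)$.
\end{definition}

Admissible fields may translate each branch point, so \eqref{wdef} rules out point forces there.

\begin{lem}\label{lem:cutoff}
Let $S\subset\Sigma$ be finite and contain the branch points. Suppose \eqref{wdef} holds for all smooth $\varphi$ that are constant near each point of $S$. Then it holds for all admissible $\varphi$, and for $\varphi=B\circ f$ with $B\in C^\infty(\R^n;\R^n)$.
\end{lem}

\begin{proof}
Near $p\in S$ we have $e^\lambda\approx|z|^{m-1}$. In both cases $|\nabla\varphi|\le Ce^\lambda$ and $e^{-\lambda}\Delta\varphi\in L^2$, and hence $|\varphi-\varphi(p)|\le C|z|^m$. Let $\eta$ be smooth, with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$. The field $\varphi_k^p=\eta(-k^{-1}\log|z|)(\varphi-\varphi(p))$ is supported in $\{|z|\le e^{-k}\}$, and
\[
e^{-\lambda}|\nabla\varphi^p_k|\le C,\qquad e^{-\lambda}|\Delta\varphi^p_k|\le Ce^{-\lambda}|\Delta\varphi|+\frac{C}{k|z|}\mathbf 1_{\{e^{-2k}<|z|<e^{-k}\}} .
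\]
The last term has $L^2$ norm $O(k^{-1/2})$. So both sides of \eqref{wdef}, evaluated at $\varphi_k^p$, tend to zero. The field $\varphi-\sum_p\varphi_k^p$ lies in $W^{2,2}\cap W^{1,\infty}$ and is constant near each point of $S$. It satisfies \eqref{wdef} by mollification, and we let $k\to\infty$.
\end{proof}

We turn to the potentials. If $Y$ is a bounded tangent field with $\nabla^fY\in L^2(\mu)$, then
\begin{equation}\label{ibp}
\int\dv_fY\,d\mu=0,
\end{equation}
because cutting off at $|z|\approx r$ near a branch point produces an error $O(r^m)$. Let $\Phi\in C^2(\R^n\times\G)$, extended to a neighborhood of $\G$ by a fixed retraction. Along a variation, $\partial_sP$ is the sum of $(I-P)\nabla^f\varphi$ and its transpose. Set $T_\Phi=\Phi P+(I-P)(\partial_P\Phi+\partial_P\Phi^T)P$. Using \eqref{ibp} with $Y=T_\Phi^T\varphi$, we obtain
\begin{equation}\label{HPhi}
\frac{d}{ds}\Big|_{s=0}\la V(f_s),\Phi\ra=\int\nabla_x\Phi\cdot\varphi+T_\Phi:\nabla^f\varphi\,d\mu=\int H_\Phi\cdot\varphi\,d\mu,
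\end{equation}
where $H_\Phi=\nabla_x\Phi-\dv_fT_\Phi$. By \eqref{gradP}, $H_\Phi$ is a function of $(x,P,A)$ that is affine in $A$, and
\begin{equation}\label{HPhibound}
|H_\Phi|\le C\|\Phi\|_{C^2}(1+|A|).
\end{equation}
If $\Phi$ depends only on $x$, then $H_\Phi=(I-P)\nabla\Phi-\Phi H$.

Fix a Hilbert space $\cH$ that contains $C_c^\infty(\R^n\times\G)$ and embeds compactly in $C_0^2(\R^n\times\G)$. A weighted Sobolev space of high order will do. On sets of bounded mass, varifold convergence is the same as convergence in the norm $\|\cdot\|_*$ of $\cH^*$. For $V=V(f)$ and $0\le\delta\le1$ define
\begin{gather*}
Q_V(\Phi,\Psi)=\int H_\Phi\cdot H_\Psi\,d\mu,\qquad \cA_{V,\delta}(\Phi)=\frac12Q_V(\Phi,\Phi)+\frac\delta2\|\Phi\|_\cH^2,\\
\cA^*_{V,\delta}(\ell)=\sup_{\Phi\in\cH}\big\{\la\ell,\Phi\ra-\cA_{V,\delta}(\Phi)\big\}\quad\text{for }\ell\in\cH^* .
\end{gather*}
By \eqref{HPhibound},
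\begin{equation}\label{coercive}
\|\ell\|_*^2\le C\big(1+|V|+E(V)\big)\cA^*_{V,\delta}(\ell).
\end{equation}
For $\delta>0$, the conjugate $\cA^*_{V,\delta}$ is a continuous quadratic form. Its derivative at $\ell$ is the unique $\Psi\in\cH$ with
\begin{equation}\label{duality}
\la\ell,\Phi\ra=Q_V(\Psi,\Phi)+\delta(\Psi,\Phi)_\cH\quad\text{for all }\Phi\in\cH,
\end{equation}
and $\cA^*_{V,\delta}(\ell)=\cA_{V,\delta}(\Psi)$.

We end the section with the estimate behind our compactness theorem. It rests on Rivi\`ere's conservation laws \cite{Riv1}, which come from the translation, rotation and dilation invariance of $W$ \cite{Bernard}. These laws were applied to the inhomogeneous equation in \cite{BWW,PR1} and to an isolated branch point in \cite{BR}. We need a bound that does not depend on the position of the branch points, since these may collide.

\begin{lem}\label{lem:L3}
There is $\varepsilon_0=\varepsilon_0(n)>0$ with the following property. Let $f$ be a surface with Willmore operator $w$, and let $\D$ be a holomorphic chart with $\int_\D|A|^2\,d\mu\le\varepsilon_0$. Assume that $\|w\|\le\Lambda$, and that $|\lambda|\le\Lambda$ on $\Omega=\{\frac12<|z|<1\}$. Then
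\[
\|e^\lambda H\|_{L^3(\D_{1/2})}\le C(n,\Lambda).
\]
\end{lem}

\begin{proof}
Put $\alpha=e^\lambda|A|$, so that $\|\alpha\|_{L^2(\D)}^2\le\varepsilon_0$. Fix $\zeta\in C_c^\infty(\D)$ with $\zeta=1$ on $\D_{1/2}$. Constants $C_\Lambda$ depend on $n$ and $\Lambda$.

\textbf{Step 1: The source term.} Let $\tilde f=\zeta(f-f(z_0))$ with $z_0\in\Omega$. Since $\Delta f=e^{2\lambda}H$, we have $|\Delta\tilde f|\le\alpha|\nabla\tilde f|+C_\Lambda(1+\alpha)$. Therefore
\[
\|\nabla\tilde f\|_{L^6}\le C\|\Delta\tilde f\|_{L^{3/2}}\le C\sqrt{\varepsilon_0}\,\|\nabla\tilde f\|_{L^6}+C_\Lambda .
\]
The left side is finite because $f$ is Lipschitz. For small $\varepsilon_0$ we get $\|e^\lambda\|_{L^6(\D)}\le C_\Lambda$, and so $\|e^{2\lambda}w\|_{L^{3/2}(\D)}\le C_\Lambda$. Let $U$ be the Newtonian potential with $\Delta U=e^{2\lambda}w$ in $\D$. Then $\|\nabla U\|_{L^6(\D)}\le C_\Lambda$.

\textbf{Step 2: Translations.} Let $\D'$ be $\D$ with the branch points removed. Every smooth curl-free field with compact support in $\D'$ is the gradient of an admissible $\varphi\in C_c^\infty(\D)$. By \eqref{wdef}, the distribution $\nabla H-F-\nabla U$ annihilates all such fields. De Rham's theorem gives an $\R^n$-valued distribution $L$ on $\D'$ with
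\begin{equation}\label{Ldef}
\nabla^\perp L=\nabla H-F-\nabla U,\qquad\nabla^\perp=(-\partial_2,\partial_1).
\end{equation}
On a bounded Lipschitz domain, Ne\v cas' inequality \cite{AG} bounds the $L^{3/2}$ distance of a distribution from its mean by the $W^{-1,3/2}$ norm of its gradient. Also $L^1\subset W^{-1,3/2}$ in two dimensions. Hence $L\in L^{3/2}_{loc}(\D')$, and after subtracting a constant, $\|L\|_{L^{3/2}(\Omega)}\le C_\Lambda$.

Near a branch point we need only qualitative information, with constants that may depend on $f$. Center the coordinate there, so that $e^\lambda\approx|z|^{m-1}$. Let $\Omega_r=\{r/4<|z|<r\}$, and let $L_r$ be the mean of $L$ over $\Omega_r$. We have $|H|\le Ce^{-\lambda}\alpha$ and $|F|\le Ce^{-\lambda}\alpha^2$. The rescaled inequality thus gives, as $r\to0$,
\[
\Big(r^{-2}\int_{\Omega_r}|L-L_r|^{3/2}\Big)^{2/3}\le\frac Cr\Big(\|H\|_{L^2(\Omega_r)}+\|F\|_{L^1(\Omega_r)}+\|\nabla U\|_{L^1(\Omega_r)}\Big)=o(r^{-m}).
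\]
In particular $|L_{r/2}-L_r|=o(r^{-m})$, and summing over dyadic scales gives $|L_r|=o(r^{-m})$. Consequently
\begin{equation}\label{decay}
\Big(r^{-2}\int_{\Omega_r}\big(e^\lambda|L|+e^\lambda|H|\big)^{3/2}\Big)^{2/3}=o(r^{-1}).
\end{equation}

\textbf{Step 3: Rotations and dilations.} We treat the two together in the Clifford algebra of $\R^n$, where the product of two vectors is $uv=u\cdot v+u\wedge v$. The bivector $\tau=e^{-2\lambda}\partial_1f\,\partial_2f$ satisfies
\[
\tau^2=-1,\qquad\partial_1f\,\tau=\partial_2f,\qquad\partial_2f\,\tau=-\partial_1f,\qquad|\nabla\tau|=\alpha .
\]
Being bounded, it belongs to $W^{1,2}(\D)$ across the branch points. Define
\[
Z_1=H\,\partial_1f-L\,\partial_2f,\qquad Z_2=H\,\partial_2f+L\,\partial_1f .
\]
Since $H$ is normal, the two terms of $Z_1$ are orthogonal. Thus
\begin{equation}\label{CR}
Z_2=Z_1\tau,\qquad Z_1=-Z_2\tau,\qquad|Z_1|\ge e^\lambda|H| .
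\end{equation}
The matrix in \eqref{stress} is symmetric with trace $-|H|^2$. Hence $F_l\,\partial_lf=-e^{2\lambda}|H|^2=-H\,\Delta f$. Multiply the $l$th component of \eqref{Ldef} on the right by $\partial_lf$ and sum over $l$. This yields
\begin{equation}\label{divZ}
\partial_1Z_1+\partial_2Z_2=\partial_lU\,\partial_lf\quad\text{in }\D'.
\end{equation}
To justify the computation, use a mollification $f^\epsilon$ of $f$ in the multiplier. The left side of \eqref{Ldef} becomes $\partial_1(L\,\partial_2f^\epsilon)-\partial_2(L\,\partial_1f^\epsilon)$. The term $\nabla H$ becomes $\partial_l(H\,\partial_lf^\epsilon)-H\,\Delta f^\epsilon$. All terms converge, since $\nabla f^\epsilon\to\nabla f$ boundedly almost everywhere and $\Delta f^\epsilon\to\Delta f$ in $L^2_{loc}$.

By \eqref{decay}, we have $Z\in L^{3/2}(\D)$, and $r^{-1}\int_{\Omega_r}|Z|\to0$ at each branch point. A cut-off argument then shows that \eqref{divZ} holds in all of $\D$. By Step 1, its right side is bounded by $C_\Lambda$ in $L^3(\D)$.

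\textbf{Step 4: Higher integrability.} Let $N$ be the Newtonian potential of the right side of \eqref{divZ}, so that $|\nabla N|\le C_\Lambda$ in $\D$. Write $Z=\nabla N+\nabla^\perp X$, where $X\in W^{1,3/2}(\D)$ has mean zero on $\Omega$. By Step 2 and the Sobolev inequality, $\|X\|_{L^3(\Omega)}\le C_\Lambda$. For $Y=\zeta X$, the relations \eqref{CR} become
\[
\nabla Y=(\nabla^\perp Y)\tau+R\quad\text{in }\R^2,
\]
where $R$ is supported in $\D$ and $\|R\|_{L^3}\le C_\Lambda$. Here $\tau$ is extended by inversion in the unit circle, so that $\|\tau\|_{BMO(\R^2)}\le C\sqrt{\varepsilon_0}$. The singular integral operator $\Pi=\nabla\Delta^{-1}\dv$ fixes $\nabla Y$ and annihilates $\nabla^\perp Y$. Hence
\[
\nabla Y=\Big[\Pi\big((\nabla^\perp Y)\tau\big)-\big(\Pi\nabla^\perp Y\big)\tau\Big]+\Pi R .
\]
By the Coifman--Rochberg--Weiss theorem \cite{CRW}, the commutator of $\Pi$ with multiplication by $\tau$ has norm at most $C_p\|\tau\|_{BMO}$ on $L^p$ for $1<p<\infty$. For small $\varepsilon_0$, the bracket is therefore a linear map of $\nabla Y$ with norm at most $\frac12$ on both $L^{3/2}$ and $L^3$. The Neumann series applied to $\Pi R$ converges in both spaces. By uniqueness in $L^{3/2}$, its sum is $\nabla Y$. So $\|\nabla Y\|_{L^3}\le C_\Lambda$, and the claim follows from \eqref{CR}.
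\end{proof}

\begin{cor}\label{cor:reg}
A surface with Willmore operator $w$ is of class $W^{4,2}_{loc}$ away from its branch points, and $w$ is given almost everywhere by \eqref{flow}. The numbers $\|w\|$ and $\int H_\Phi\cdot w\,d\mu$ depend only on the varifold.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:L3} in a small chart without branch points to get $H\in L^3_{loc}$. Then alternate between the equations
\begin{equation}\label{system}
\Delta f=\tfrac12|\nabla f|^2H,\qquad\Delta H=\dv F+e^{2\lambda}w .
\end{equation}
Locally they give, in turn, $f\in W^{2,3}$, $H\in W^{1,3/2}\subset L^6$, $f\in W^{2,6}$, $H\in W^{1,3}$, $f\in W^{3,3}$, $H\in W^{2,2}$ and $f\in W^{4,2}$. Integration by parts in \eqref{firstvar} identifies $w$. The last claim is Remark \ref{rem:local} with $k=4$.
\end{proof}

\section{Existence of Solutions for the Time-Discrete Model}\label{sec:discrete}

Fix a genus bound $\gamma$. If $V$ is induced by a surface of genus at most $\gamma$, let $b(V)$ be the least value of $b(f)$ among all such surfaces. Fix one such varifold $V_0$ and a time $T>0$, and put
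\[
E_0=E(V_0),\qquad b_0=b(V_0),\qquad M=|V_0|+2E_0\sqrt T+1 .
\]
Let $\cK$ be the closure in $\cH^*$ of
\[
\big\{V(f):\ f\text{ has genus at most }\gamma,\ \ b(f)\le b_0,\ \ E(f)\le E_0,\ \ |V(f)|\le M\big\}.
\]
The set $\cK$ is compact. By Lemma \ref{lem:closed}, its elements are induced by surfaces of genus at most $\gamma$ and satisfy $E\le E_0$ and $|V|\le M$. Moreover $E$ is lower semicontinuous on $\cK$.

Let $0<\delta\le1$ and $h>0$. Given $V_k\in\cK$ and $0<s\le h$, choose
\begin{equation}\label{scheme}
V_{k,s}\in\operatorname*{argmin}_{V\in\cK}\Big\{E(V)+s\,\cA^*_{V_k,\delta}\Big(\frac{V_k-V}{s}\Big)\Big\},\qquad V_{k+1}=V_{k,h}.
\end{equation}
Minimizers exist because the second term is continuous on $\cK$. Let $\Psi_{k,s}$ solve \eqref{duality} with $V=V_k$ and $\ell=(V_k-V_{k,s})/s$. For $t=kh+s$ with $0<s\le h$, set
\begin{gather*}
V^-(t)=V_k,\quad V^+(t)=V_{k+1},\quad\tilde V(t)=V_{k,s},\quad\Psi(t)=\Psi_{k,h},\\
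d(t)=\cA_{V_k,\delta}(\Psi_{k,h}),\qquad\tilde d(t)=\cA_{V_k,\delta}(\Psi_{k,s}).
\end{gather*}
Thus $d$ is the dual potential $\cA^*$ of the discrete velocity, and $\tilde d$ is the primal potential along De Giorgi's interpolant. Step 1 below adapts the argument of \cite[Chapter 3]{AGS} and \cite[Section 4]{LS}.

\begin{prop}\label{prop:discrete}
For all $t,t'>0$, and with $C$ independent of $h$ and $\delta$,
\begin{gather}
E(V^+(t))+\int_0^t(d+\tilde d)\le E_0,\label{discdiss}\\
\|V^+(t)-V^+(t')\|_*\le C(|t-t'|+h)^{1/2},\qquad\|V^\pm(t)-\tilde V(t)\|_*\le Ch^{1/2}.\label{holder}
\end{gather}
Suppose that $|V_{k,s}|<M$ and that $V_{k,s}=V(f)$, where $f$ has genus at most $\gamma$ and $b(f)\le b_0$. Then $f$ has Willmore operator $w=H_{\Psi_{k,s}}$.
\end{prop}

\begin{proof}
\textbf{Step 1: Dissipation.} Let $m(s)\le E(V_k)$ be the minimum in \eqref{scheme}. The penalty equals $s^{-1}\cA^*_{V_k,\delta}(V_k-V)$. So $m$ is a concave function of $1/s$, with supergradient $\cA^*_{V_k,\delta}(V_k-V_{k,s})$. It follows that $m$ is locally Lipschitz on $(0,h]$ and that $m'(s)=-\cA_{V_k,\delta}(\Psi_{k,s})$ almost everywhere. Integration gives
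\[
E(V_{k+1})+h\,\cA_{V_k,\delta}(\Psi_{k,h})+\int_0^h\cA_{V_k,\delta}(\Psi_{k,s})\,ds\le E(V_k).
\]
Summing over $k$ proves \eqref{discdiss}. The bounds \eqref{holder} follow from \eqref{coercive}, \eqref{discdiss} and $m(s)\le E_0$.

\textbf{Step 2: Euler--Lagrange equation.} Let $\varphi$ be admissible and $V^r=V(f+r\varphi)$ for small $r$. If $E(V^r)\le E_0$, then $V^r\in\cK$ by \eqref{invariance}. Otherwise the functional in \eqref{scheme} exceeds $E_0\ge m(s)$ at $V^r$. In both cases its value at $V^r$ is at least $m(s)$. The penalty is quadratic and $\|V^r-V^0\|_*\le C|r|$, so
\[
0\le E(V^r)-E(V^0)-\la V^r-V^0,\Psi_{k,s}\ra+O(r^2).
\]
Divide by $r$, let $r\to0$ from both sides, and use \eqref{HPhi}.
\end{proof}

\section{Convergence to the Willmore Flow}\label{sec:conv}

\begin{definition}
A \emph{strong solution} of the Willmore flow is a smooth family of immersions of a closed oriented surface that satisfies \eqref{flow}.
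\end{definition}

\begin{definition}\label{def:weak}
Let $(f_t)$ be a family of surfaces on a time interval starting at $0$, with bounded genus and locally bounded area. Write $V(t)=V(f_t)$. The family is a \emph{weak solution} of the Willmore flow if $f_t$ has a Willmore operator $w_t$ for almost every $t$, and if for every $t$ and every $\Phi\in C_c^\infty(\R^n\times\G)$,
\begin{gather}
\la V(t),\Phi\ra-\la V(0),\Phi\ra=-\int_0^t\int H_\Phi\cdot w_s\,d\mu_s\,ds,\label{transport}\\
E(V(t))+\int_0^t\|w_s\|^2\,ds\le E(V(0)).\label{diss}
\end{gather}
The time integrands are required to be measurable.
\end{definition}

In view of \eqref{HPhi}, equation \eqref{transport} says that the surface moves with velocity $-w$. It is an equality, so no area can disappear suddenly. It also implies $\cA^*_{V,0}(-\partial_tV)\le\frac12\|w\|^2$. Hence \eqref{diss} contains the optimal dissipation inequality with integrand $\frac12\|w\|^2+\cA^*_{V,0}(-\partial_tV)$.

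By \eqref{HPhibound} and a cut-off, \eqref{transport} extends to $\Phi$ that are constant outside a compact set. Taking $\Phi=1$ and using $|H|^2\le2|A|^2$, we obtain
\begin{equation}\label{area}
|V(t)|\le|V(0)|+2E(V(0))\sqrt t .
\end{equation}
Approximating by finite sums of products, we may also let $\Phi$ depend smoothly on time. This adds $\int_0^t\la V,\partial_s\Phi\ra\,ds$ to the right side of \eqref{transport}.

We first compare the two solution concepts. The proof uses a relative energy, a method developed for geometric flows in \cite{JS,FHLS} and applied to surface diffusion in \cite{KrL}. In those works the energy is length or area. Here it involves the curvature, and we use the integration by parts formula behind Hutchinson's curvature varifolds \cite{Hutch} to turn the term linear in $A$ into a potential.

\begin{thm}[Consistency and weak--strong uniqueness]\label{thm:unique}\leavevmode
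\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Every strong solution is a weak solution. A weak solution induced by a smooth family of embeddings is a strong solution.
\item Let $\Sigma^*(t)$, $0\le t\le T$, be the images of an embedded strong solution, with varifolds $V^*(t)$. Let $P^*(x,t)$ and $A^*(x,t)$ be smooth compactly supported extensions of their tangent projections and second fundamental forms. There is $C$ such that, for every weak solution, the quantity
\[
\mathcal D(t)=\int\min\{1,\dist^2(f_t,\Sigma^*(t))\}+|P-P^*(f_t,t)|^2+|A-A^*(f_t,t)|^2\,d\mu_t
\]
satisfies $\mathcal D(t)\le C\mathcal D(0)$ on $[0,T]$. If $V(0)=V^*(0)$, then $V(t)=V^*(t)$ on $[0,T]$.
\end{enumerate}
\end{thm}

\begin{proof}
The first claim in (a) follows from \eqref{firstvar} and \eqref{HPhi}. For the second, let $v$ be the normal velocity. Then $\int H_\Phi\cdot(v+w)\,d\mu=0$ for all $\Phi$ and all times. Choose $\Phi=\Phi(x)$ vanishing on the surface, with gradient $v+w$ there. Then $H_\Phi=v+w$, so $v=-w$. We now prove (b).

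\textbf{Step 1: The relative energy.} Let $\mathcal J$ be the vector bundle over $\R^n\times\G$ of triples $(x,P,A)$, where $A$ is a symmetric bilinear form on the plane $P$ with values normal to it. Let $\mathcal J^*(t)\subset\mathcal J$ be the compact set of triples attained by $\Sigma^*(t)$. Define
\[
Y_i(x,P,t)=-(A^*)_{ij}^k\,(P-P^*)_{jk}.
\]
On any surface, $\dv_f(PY)=\nabla^f_iY_i+H\cdot Y$. By \eqref{gradP} this is affine in $A$, with linear part $-(A^*)^k_{ij}(A^k_{ij}+A^j_{ik})+H\cdot Y$. We may therefore write
\[
\dv_f(PY)=-A\cdot\Gamma(x,P,t)+\kappa(x,P,t),
\]
where $\Gamma$ is a section of $\mathcal J$, and both $\Gamma$ and $\kappa$ are smooth with compact support.

Suppose $x\in\Sigma^*(t)$ and $P=P^*$. Then $Y=0$. Also $(A^*)^k_{ij}A^j_{ik}=0$, because the index $k$ is normal in the first factor and tangential in the second. Hence $\Gamma=A^*$ at such points.

Let $\beta(x,t)$ be smooth, equal to $\dist^2(x,\Sigma^*(t))$ near $\Sigma^*(t)$, positive elsewhere, and equal to $1$ outside a compact set. Put
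\[
\Phi=\tfrac12|\Gamma|^2-\kappa+\beta+|P-P^*|^2,\qquad\rho=\tfrac12|A-\Gamma|^2+\beta+|P-P^*|^2 .
\]
Then $\Phi$ is constant outside a compact set, and $\rho=\frac12|A|^2+\Phi+\dv_f(PY)$. By \eqref{ibp}, every surface satisfies
\begin{equation}\label{relative}
\mathcal E_t(f):=\int\rho\,d\mu=E(f)+\la V(f),\Phi(t)\ra .
\end{equation}
The function $\rho$ is comparable to the integrand of $\mathcal D$. Near $\mathcal J^*(t)$ it is comparable to the squared distance from $\mathcal J^*(t)$, and elsewhere to $1+|A|^2$. Taylor's formula therefore gives the following principle:
\begin{itemize}
\item[$(*)$] Let $q(x,P,A,t)$ be smooth with $|q|\le C(1+|A|^2)$. If $q(\cdot,t)$ and its first derivatives on $\mathcal J$ vanish on $\mathcal J^*(t)$ for each $t$, then $|q|\le C\rho$.
\end{itemize}

\textbf{Step 2: Two estimates.} Let $B(x,t)$ be a smooth compactly supported extension of the normal velocity $-w^*$ of $\Sigma^*(t)$. The nonnegative functional $\mathcal E_t$ vanishes at $\Sigma^*(t)$, so its first variation $w^*+H_\Phi$ vanishes there. Thus $H_\Phi=B$ on $\mathcal J^*(t)$, and $(*)$ yields
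\begin{equation}\label{est1}
|H_\Phi-B|^2\le C\rho .
\end{equation}

Let $X_s$ be the flow of $B$ from time $t$ to time $t+s$. It acts on $\mathcal J$ by smooth maps that are affine in $A$, and it carries $\mathcal J^*(t)$ to $\mathcal J^*(t+s)$. By the area formula, $\mathcal E_{t+s}(X_s\circ f)=\int\rho_s(f,P,A,t)\,d\mu$ for a smooth function $\rho_s$ that is quadratic in $A$ and does not depend on the surface. For each $s$, the function $\rho_s$ is nonnegative and vanishes on $\mathcal J^*(t)$, so its first derivatives vanish there too. Hence $(*)$ applies to $q=\partial_s\rho_s|_{s=0}$.

If $f$ has Willmore operator $w$, we can compute the same derivative from \eqref{relative}, Lemma \ref{lem:cutoff} and \eqref{HPhi}. This gives
\begin{equation}\label{est2}
\int(w+H_\Phi)\cdot B\,d\mu+\la V(f),\partial_t\Phi\ra=\int q\,d\mu\le C\mathcal E_t(f).
\end{equation}

\textbf{Step 3: Gronwall's inequality.} Let $\mathcal E(t)=\mathcal E_t(f_t)$. This function is bounded, and it is lower semicontinuous by Lemma \ref{lem:closed}. Add \eqref{transport} and \eqref{diss}, and then use \eqref{est2}:
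\[
\mathcal E(t)-\mathcal E(0)\le\int_0^t\Big(-\int(w+H_\Phi)\cdot(w+B)\,d\mu_s+C\mathcal E(s)\Big)ds .
\]
Since $-u\cdot v\le\frac14|u-v|^2$, estimate \eqref{est1} bounds the right side by $C\int_0^t\mathcal E$. Therefore $\mathcal E(t)\le e^{Ct}\mathcal E(0)$, which proves the estimate for $\mathcal D$.

If $V(0)=V^*(0)$, then $\mathcal D\equiv0$. So $V(t)$ is the varifold of $\Sigma^*(t)$ with some integer multiplicity function. Testing \eqref{ibp} with fields tangent to $\Sigma^*(t)$ shows that the multiplicity is constant on each component. By \eqref{transport} these constants are continuous in $t$, so they equal one.
\end{proof}

We now come to existence. The next theorem takes the place of an energy convergence hypothesis. Its condition on $b$ excludes degenerating necks, for which energy quantization is known to require further assumptions \cite{LR}.

\begin{thm}[Compactness]\label{thm:compact}
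There is $\eta_0=\eta_0(n)>0$ with the following property. Let $f_j$ be surfaces of genus at most $\gamma$ with bounded areas and energies. Assume that $V(f_j)\to V$ and
\begin{equation}\label{smallloss}
\limsup_{j\to\infty}E(f_j)<E(V)+\eta_0 .
\end{equation}
Then there is a surface $f$ of genus at most $\gamma$ with $V(f)=V$ such that, along a subsequence:
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $|V(f_j)|\to|V|$, $K(f_j)=K(f)$, and $b(f)\le b(f_j)$.
\item Suppose also that $b(f)=b(f_j)$ and that the $f_j$ have Willmore operators with $\sup_j\|w_j\|<\infty$. Then $E(f_j)\to E(f)$, and $f$ has a Willmore operator with $\|w\|\le\liminf\|w_j\|$. For all $\Phi,\Psi\in C_0^2(\R^n\times\G)$,
\[
Q_{V(f_j)}(\Phi,\Psi)\to Q_V(\Phi,\Psi),\qquad\int H_\Phi\cdot w_j\,d\mu_j\to\int H_\Phi\cdot w\,d\mu .
\]
\end{enumerate}
\end{thm}

\begin{thm}[Global existence]\label{thm:exist}
For every surface $f_0$ there is a weak solution on $[0,\infty)$ starting from $f_0$, whose genus never exceeds that of $f_0$. It also satisfies
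\begin{equation}\label{Wdiss}
W(f_t)+\int_0^t\|w_s\|^2\,ds\le W(f_0)\quad\text{for all }t\ge0.
\end{equation}
The integer $\chi(\Sigma_t)+b(f_t)$ changes at most $E(f_0)/\eta_0$ times. Moreover, every strong solution on a bounded interval $[0,T^*)$ extends to a weak solution on $[0,\infty)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Let $\eta_0=\min\{1,\varepsilon_0/4\}$.

\textbf{Step 1: Topology.} A component escaping to infinity would carry away energy at least $4\pi$, which contradicts \eqref{smallloss}. So \ref{F4} applies and provides $f$, $S$ and $\psi_j$, and the areas converge. Since $E\pm K$ are lower semicontinuous, $\limsup|K(f_j)-K(f)|<\eta_0$. By \eqref{GB}, $K(f_j)=K(f)$ for large $j$.

Choose disjoint coordinate discs $D_p$ around the points $p\in S$, on whose union $f$ has energy less than $\eta_0$. Let $R_j$ be the closure of $\Sigma_j\setminus\psi_j(\Sigma\setminus\bigcup D_p)$. By \eqref{smallloss} and lower semicontinuity outside the discs, $f_j$ has energy less than $2\eta_0$ on $R_j$ for large $j$. By \ref{F2}, $R_j$ has no closed component. It has $\#S$ boundary circles, so $\chi(R_j)\le\#S$, with equality only if $R_j$ consists of $\#S$ discs. Now \eqref{GB} gives
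\[
b(f_j)-b(f)=\chi(\Sigma)-\chi(\Sigma_j)=\#S-\chi(R_j)\ge0 .
\]
This proves (a). Under the hypotheses of (b), it also shows that $R_j$ is a disjoint union of discs $R_j^p$, bounded by the curves $\psi_j(\partial D_p)$.

\textbf{Step 2: Charts.} Let $p\in S$, and take a coordinate $z$ centered at $p$ with $D_p=\D$. By solving a Beltrami equation, we correct $\psi_j$ by diffeomorphisms that tend to the identity in $C^\infty_{loc}$. We can thus assume that $\psi_j$ is holomorphic near $\{r_j\le|z|\le1\}$, where $r_j\to0$ slowly.

Let $\phi_j:R_j^p\to\overline\D$ be a Riemann map that sends some point outside the image of this annulus to $0$. By reflection, $\phi_j\circ\psi_j$ extends to a univalent function on $\{r_j<|z|<1/r_j\}$. This function omits $0$ and preserves the unit circle and its two sides. Such functions form a normal family, and every limit is a rotation. After passing to a subsequence and rotating, the maps $u_j=f_j\circ\phi_j^{-1}$ satisfy
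\[
u_j\rightharpoonup f\ \text{ in }W^{2,2}_{loc}(\overline\D\setminus\{0\}),\qquad\int_\D|A_j|^2\,d\mu_j\le4\eta_0\le\varepsilon_0 .
\]
Their functions $\lambda_j$ are uniformly bounded, for large $j$, on each compact subset of $\overline\D\setminus\{0\}$. Around a point $p\notin S$, the Beltrami correction on a small disc gives such charts directly.

\textbf{Step 3: Energy convergence.} In each of these charts, Lemma \ref{lem:L3} bounds $e^{\lambda_j}H_j$ in $L^3(\D_{1/2})$. On compact subsets of $\D\setminus\{0\}$, the stresses \eqref{stress} of $u_j$ are bounded in $L^1$, which embeds compactly in $W^{-1,3/2}$. By \eqref{system}, $\Delta H_j$ is precompact in $W^{-2,3/2}_{loc}$ there. Since $H_j$ is locally bounded in $L^2$, it is precompact in $L^{3/2}_{loc}(\D\setminus\{0\})$. Combined with the $L^3$ bound, this gives
\[
e^{\lambda_j}H_j\to e^\lambda H\quad\text{in }L^2(\D_{1/2}).
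\]
Thus $H_j\circ\psi_j\to H$ in $L^2_{loc}(\Sigma\setminus S)$, and no Willmore energy is lost in the discs $R_j^p$. Hence $W(f_j)\to W(f)$. As $K(f_j)=K(f)$, we also have $E(f_j)\to E(f)$.

\textbf{Step 4: The limits.} Let $\Sigma^r$ be $\Sigma$ with the discs of radius $r$ around $S$ removed. The convergence of energy and area implies that $A_j\circ\psi_j\to A$ strongly in $L^2(\Sigma^r)$, and that
\begin{equation}\label{tight}
\lim_{r\to0}\limsup_{j\to\infty}\int_{\Sigma_j\setminus\psi_j(\Sigma^r)}(1+|A_j|^2)\,d\mu_j=0 .
\end{equation}
Let $w$ be a weak limit of $w_j\circ\psi_j$ in $L^2_{loc}(\Sigma\setminus S)$. Then $\|w\|\le\liminf\|w_j\|$. The two limits displayed in (b) follow from \eqref{HPhibound}, \eqref{tight} and the Cauchy--Schwarz inequality.

Finally, let $\varphi$ be smooth and constant near each point of $S$. For small $r$, extend $\varphi\circ\psi_j^{-1}$ from $\psi_j(\Sigma^r)$ by constants to the complementary discs. The result is admissible for $f_j$. We pass to the limit in \eqref{wdef}, using the strong convergence of $A_j\circ\psi_j$ and the weak $L^2$ convergence of the Christoffel symbols on $\Sigma^r$. By Lemma \ref{lem:cutoff}, $w$ is the Willmore operator of $f$.
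\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $\gamma$ be the genus of $f_0$. Take any $V_0$ induced by a surface of genus at most $\gamma$ and any $T>0$, and use the notation of Section \ref{sec:discrete}.

\textbf{Step 1: A neighborhood without defects.} The set $\mathcal U=\{V\in\cK:E(V)>E_0-\eta_0\}$ is relatively open in $\cK$. Every sequence in $\cK$ with limit in $\mathcal U$ satisfies \eqref{smallloss}. By Theorem \ref{thm:compact}(a), the functions $|V|$ and $K(V)$ are continuous on $\mathcal U$. For the same reason, $b(V)$ is lower semicontinuous and at most $b_0$ there. Hence
\[
\cO=\{V\in\mathcal U:\ b(V)=b_0,\ |V|<M\}
\]
is a relatively open neighborhood of $V_0$.

For $V\in\cO$, set $\sigma(V)=\|w\|$ if $V$ is induced by a surface of genus at most $\gamma$ with $b(f)=b_0$ and Willmore operator $w$. Otherwise set $\sigma(V)=\infty$. This is well defined by Corollary \ref{cor:reg}. If a sequence of such surfaces converges to a point of $\cO$, the limit in Theorem \ref{thm:compact} satisfies $b_0=b(V)\le b(f)\le b_0$. So part (b) applies whenever $\sigma$ is bounded along the sequence. It follows that $\sigma$ is lower semicontinuous on $\cO$, and that the maps
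\begin{equation}\label{maps}
V\mapsto Q_V,\qquad V\mapsto G_\Phi(V):=\int H_\Phi\cdot w\,d\mu
\end{equation}
are continuous on each set $\{\sigma\le\Lambda\}$. The first map is continuous in the norm of bilinear forms on $\cH$, because $\cH$ embeds compactly in $C_0^2$.

\textbf{Step 2: Choice of parameters.} For $i\in\mathbb N$, the set
\[
\cK_i=\{V\in\cO:\ \dist(V,\cK\setminus\cO)\ge1/i,\ \ \sigma(V)\le i^2\}
\]
is compact. Let $\delta_i=1/i$. By uniform continuity we can choose $h_i\le i^{-2}$ such that
\begin{equation}\label{Qclose}
\|Q_V-Q_{V'}\|\le\delta_i\quad\text{whenever }V,V'\in\cK_i\text{ and }\|V-V'\|_*\le h_i^{1/3}.
\end{equation}
Run the scheme \eqref{scheme} with $(h_i,\delta_i)$. By \eqref{holder} and the Arzel\`a--Ascoli theorem, a subsequence of $V_i^\pm$ and $\tilde V_i$ converges uniformly to one continuous curve $V:[0,T]\to\cK$ with $V(0)=V_0$. Let $t_1>0$ be the first time at which $V(t)\notin\cO$, or $t_1=T$ if there is none.

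By \eqref{discdiss}, the set where one of $d_i(t)$, $d_i(t-h_i)$, $\tilde d_i(t)$ exceeds $i^2$ has measure at most $3E_0i^{-2}$. By the Borel--Cantelli lemma, almost every $t\in(0,t_1)$ lies outside this set for all large $i$. Fix such a $t$.

For large $i$, the three states $V_i^+(t)$, $V_i^-(t)=V_i^+(t-h_i)$ and $\tilde V_i(t)$ lie in $\cO$, at distance at least $1/i$ from $\cK\setminus\cO$. Proposition \ref{prop:discrete} identifies their Willmore operators. By \eqref{HPhibound}, these have norm at most $C(i^2/\delta_i)^{1/2}\le i^2$. So all three states lie in $\cK_i$. By \eqref{holder}, we may use \eqref{Qclose} to replace the frozen form $Q_{V_i^-}$ by the current one. Writing $\Psi_i=\Psi_i(t)$, we obtain
\begin{equation}\label{slopes}
\sigma(V_i^+(t))^2=Q_{V_i^+(t)}(\Psi_i,\Psi_i)\le2d_i(t),\qquad\sigma(\tilde V_i(t))^2\le2\tilde d_i(t).
\end{equation}
For $\Phi\in C_c^\infty(\R^n\times\G)$, set $g_i(t)=h_i^{-1}\la V_i^-(t)-V_i^+(t),\Phi\ra$. Then \eqref{duality} and \eqref{Qclose} give
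\begin{equation}\label{gi}
|g_i(t)-G_\Phi(V_i^+(t))|\le2\delta_i\|\Psi_i\|_\cH\|\Phi\|_\cH\le C_\Phi\big(\delta_id_i(t)\big)^{1/2}.
\end{equation}

\textbf{Step 3: Dissipation.} By \eqref{slopes} and the lower semicontinuity of $\sigma$, for almost every $t<t_1$,
\[
\tfrac12\sigma(V(t))^2\le\liminf d_i(t),\qquad\tfrac12\sigma(V(t))^2\le\liminf\tilde d_i(t).
\]
The dual and the primal potential thus each supply half of the dissipation. Fatou's lemma and \eqref{discdiss} yield
\[
E(V(t))+\int_0^t\sigma(V(s))^2\,ds\le E_0\quad\text{for all }t\le t_1 .
\]
In particular $\sigma(V(t))$ is finite almost everywhere. Choose surfaces $f_t$ of genus at most $\gamma$ that induce $V(t)$ and that have a Willmore operator whenever $\sigma(V(t))<\infty$. Then \eqref{diss} holds on $[0,t_1]$.

The function $K$ is continuous on $\mathcal U$ and takes values in $2\pi\mathbb Z$, so $K(V(t))$ is constant on $[0,t_1)$. This gives \eqref{Wdiss} for $t<t_1$, and by lower semicontinuity for $t=t_1$.

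\textbf{Step 4: The equation of motion.} Let $g(t)=G_\Phi(V(t))$. This function is measurable by the continuity of \eqref{maps} on the sets $\{\sigma\le\Lambda\}$. The same continuity, together with \eqref{slopes} and \eqref{gi}, shows that for every $\Lambda$,
\[
(g_i-g)\mathbf 1_{\{d_i\le\Lambda\}}\to0\quad\text{almost everywhere in }(0,t_1).
\]
The set $\{d_i>\Lambda\}$ has measure at most $E_0/\Lambda$, so $g_i\to g$ in measure. By \eqref{coercive} we have $g_i^2\le C_\Phi d_i$. Hence $g_i$ is bounded in $L^2$, and $g_i\to g$ in $L^1(0,t_1)$. On the other hand, $\int_0^tg_i\to\la V_0-V(t),\Phi\ra$. This proves \eqref{transport}, so $(f_t)$ is a weak solution on $[0,t_1]$.

\textbf{Step 5: Continuation.} By \eqref{area}, $|V(t_1)|<M$. If $t_1<T$, we must therefore have
\[
E(V(t_1))\le E(V_0)-\eta_0\qquad\text{or}\qquad b(V(t_1))<b(V_0).
\]
Start with $V_0=V(f_0)$, and repeat the construction from $V(t_1)$ on the remaining time interval. The relations \eqref{transport}, \eqref{diss} and \eqref{Wdiss} are preserved under concatenation. The first alternative occurs at most $E(f_0)/\eta_0$ times. The second cannot occur infinitely often in a row, since $b$ is a nonnegative integer. So we reach time $T$ after finitely many stages.

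Continuing on $[T,2T]$, $[2T,3T]$ and so on gives a global solution. The value of $K=2\pi(\chi+b)$ can change only at the end of a stage that leaves $\mathcal U$. This happens at most $E(f_0)/\eta_0$ times in total.

Finally, consider a strong solution on $[0,T^*)$ with $T^*<\infty$. By \eqref{transport}, \eqref{diss} and \eqref{area}, its varifolds have bounded mass and form a $\frac12$-H\"older curve in $\cH^*$. They therefore converge as $t\uparrow T^*$. By Lemma \ref{lem:closed}, the limit is induced by a surface, and \eqref{transport} and \eqref{diss} hold at $t=T^*$. We append a global weak solution starting from this surface.
\end{proof}

\end{document}
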